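\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}

\newtheorem{propo}{Proposition}
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corollary}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CB}{\mathbf{C}}
\newcommand{\NB}{\mathbf{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title[Gow's argument and character varieties]{Gow's argument and the boundary complexes of character varieties}
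\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dual boundary complex of every generic $\GL_n$- or $\SL_n$-character variety of positive genus is homotopy equivalent to a sphere, as conjectured by Katzarkov, Noll, Pandit, and Simpson. This includes the twisted character varieties of closed surfaces. The result is a geometric analogue of a congruence given by the divisibility argument behind Gow's theorem.
\end{abstract}

\maketitle

A conjecture of Katzarkov, Noll, Pandit, and Simpson \cite{KNPS, Si} predicts that the dual boundary complex $\DD(M)$ of a smooth character variety $M$ of dimension $d$ is homotopy equivalent to $S^{d-1}$. It is called the homotopy type conjecture, or the weak geometric $P=W$ conjecture. Here $\DD(M)$ is the dual complex of the boundary of a simple normal crossing compactification; its homotopy type depends only on $M$, see \cite{Th}. The conjecture was proved for punctured spheres in rank $2$ by Simpson \cite{Si}, following work of Komyo \cite{Ko}. Su \cite{Su1, Su2} proved it for $\GL_n$ in every genus, provided that the monodromy at some puncture is regular semisimple. There are also results for singular character varieties, in genus one \cite{MMS} and in rank two \cite{AFF}. When no puncture is regular, Mellit's curious hard Lefschetz theorem \cite{Me} for $\GL_n$ shows that $\DD(M)$ has the rational cohomology of a sphere. To our knowledge the homotopy type has remained open in this case, which contains the twisted character varieties of closed surfaces, the original setting of the cohomological $P=W$ conjecture.

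We will remove the regularity hypothesis in every positive genus. Let $G$ be $\GL_n(\CC)$ or $\SL_n(\CC)$ with $n \geq 2$, let $r$ be its rank, and let $\bar{G}=\PGL_n(\CC)$. Let $g,k \geq 1$, and let $C_1, \ldots,C_k$ be semisimple conjugacy classes of $\SL_n(\CC)$ which are {\it generic}:
\begin{equation}\label{generic}
  \mbox{if }0<m<n\mbox{ and }m\mbox{ eigenvalues are chosen from each }C_j,\mbox{ their total product is not }1.
\end{equation}
(Eigenvalues are counted with multiplicity. For $\GL_n$, rescaling the classes to have determinant $1$ loses nothing.) Set
\begin{equation}\label{def-M}
  X:=\Bigl\{(c_j,a_i,b_i) \in \prod_j C_j \times G^{2g} \Bigm| c_1 \cdots c_k[a_1,b_1] \cdots [a_g,b_g]=1\Bigr\},\qquad M:=X/\bar{G},
\end{equation}
where $[a,b]=aba^{-1}b^{-1}$. Taking determinants on an invariant subspace, we see from \eqref{generic} that every tuple in $X$ is irreducible on $\CC^n$. So $X \to M$ is a principal $\bar{G}$-bundle. By \cite[Theorem 2.1.5]{HLR1}, the affine variety $M$ is smooth of pure dimension
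$$d=(2g-2)\dim G+\sum_j \dim C_j+2(r-n+1).$$
(For $\SL_n$, use the finite \'etale cover $X_{\SL_n} \times \Gm^{2g} \to X_{\GL_n}$ that rescales the $a_i$ and $b_i$.)

Theorem \ref{main} below shows that $\DD(M) \simeq S^{d-1}$ for all of these varieties. The case of a closed surface reads as follows.

\begin{corollary}\label{closed}
Let $g \geq 2$, let $\zeta$ be a primitive $n$th root of unity, and let
$$M=\bigl\{(a_i,b_i) \in G^{2g} \mid [a_1,b_1] \cdots [a_g,b_g]=\zeta I_n\bigr\}/\bar{G}.$$
Then $\DD(M)$ is homotopy equivalent to $S^{d-1}$, where $d=(2g-2)n^2+2$ if $G=\GL_n(\CC)$ and $d=(2g-2)(n^2-1)$ if $G=\SL_n(\CC)$.
\end{corollary}

The result is motivated by Gow's theorem \cite{Gow} on products of two regular semisimple classes in a finite group of Lie type in characteristic $p$, in the form given by Guralnick and Tiep \cite{GT}. They split the Frobenius formula into the part lying above the Steinberg character and a remainder, and show that the remainder is divisible by a higher power of $p$. The group-theoretic input is that $p$ divides the index of a centralizer \cite[Proposition 2]{GT}, and the tori containing the two classes play no role. The same splitting applies to the variety in Corollary \ref{closed}. If $G=\SL_n$, $q$ is a power of $p$, and $\zeta \in \FF_q$, then
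$$|M(\FF_q)|=\sum_{\chi \in \mathrm{Irr}(\SL_n(q))}\Bigl(\frac{|\SL_n(q)|}{\chi(1)}\Bigr)^{2g-2}\,\frac{\chi(\zeta I_n)}{\chi(1)} \equiv 1 \pmod p,$$
since only the Steinberg character has defect zero.

A congruence can only detect an Euler characteristic. We therefore work with varieties in place of character sums, and with the affine line in place of $p$. Proposition \ref{nonreg} resembles the divisibility of the index. Proposition \ref{gow} resembles Gow's count, with an open torus as the Steinberg term. Lemma \ref{smith} shows that the answer is unchanged when the torus containing a regular element is not split.

Several ingredients come from earlier work. Simpson \cite{Si} introduced the method of cutting along curves and discarding strata fibered in affine lines. Our stratification is a variant of those of Deodhar \cite{De}, Mellit \cite{Me}, and Su \cite{Su1}, and the use of motives to cancel affine factors is due to Su \cite{Su2}. Berkovich spaces, and the model $(T \times T)/W$ with which we compare $M$, appear in \cite{MMS}.

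\smallskip
We first fix some conventions. Varieties are reduced and quasi-projective, possibly reducible. A {\it stratification} is a finite partition that can be ordered so that every initial union is closed. A {\it tower} is a composite of Zariski locally trivial fibrations whose fibers are affine spaces. We form bundles associated to principal bundles without comment, see \cite[Proposition 7.1]{MFK}.

Topological spaces are locally compact, Hausdorff, and of finite cohomological dimension. Fix a prime $\ell$; cohomology has coefficients in $\FF:=\FF_\ell$. A space $E$ is {\it negligible} if $H^*_c(E)=0$, and {\it point-like} if it is compact and has the cohomology of a point. A map $f:E \to S$ is {\it spherical of degree $e$} if
$$Rf_!\FF \cong \FF[-e].$$
In that case $H^{i+e}_c(E) \cong H^i_c(S)$. The stalk of $Rf_!\FF$ at $s$ computes $H^*_c(E_s)$, where $E_s=f^{-1}(s)$. Hence $E$ is negligible if all fibers of $f$ are, and a proper map with point-like fibers is spherical of degree $0$. Also, if $E' \to E$ is spherical of degree $m$, then $E \to S$ is spherical of degree $e$ if and only if $E' \to S$ is spherical of degree $e+m$.

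Give $\CC$ the trivial absolute value. For a variety $V$ over a complete non-archimedean field $K \supseteq \CC$, let $V^\an$ be the topological space underlying its Berkovich analytification. We apply the above terms to varieties and morphisms through $V \mapsto V^\an$. We will use the following known facts.

\begin{enumerate}[\rm(F1)]
\item The quotient of a negligible, respectively point-like, space by a finite group is negligible, respectively point-like. This is Floyd's theorem, a consequence of Smith theory and transfer; see \cite{Fl} and \cite[\S II.19]{Br}.

\item The space $V^\an$ is locally compact, Hausdorff, paracompact, and finite-dimensional. Analytification preserves open embeddings, closed embeddings, and proper maps. The fiber of $V_1^\an \to V^\an$ at $x$ is the analytification of the algebraic fiber over the completed residue field of $x$. We have $(V/\Gamma)^\an=V^\an/\Gamma$ for a finite group $\Gamma$, and $V^\an=V_{K'}^\an/\mathrm{Gal}(K'/K)$ for a finite Galois extension $K'/K$. See \cite{Be1, Be2}. By (F1), to prove that $V$ is negligible or point-like we may thus pass to a sufficiently large finite extension of $K$.

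\item Projective spaces are point-like \cite[\S6.1]{Be1}, so affine spaces of positive dimension are negligible. By the Bruhat decomposition and (F2), all forms of flag varieties are point-like.

\item Let $T$ be a split torus with real cocharacter space $\ft$. The tropicalization map $T^\an \to \ft$ is proper with contractible fibers. For $K=\CC$ there is a strong deformation retraction of $T^\an$ onto a copy of $\ft$ which commutes with the automorphisms of the group $T$, and whose values at positive times are norms on $\CC(T)$. See \cite[\S6.1]{Be1} and \cite[\S2]{Th}.

\item Let $V$ be smooth and connected over $\CC$. A simple normal crossing compactification of $V$ canonically determines a closed subset $\Sigma \subseteq V^\an$, its {\it skeleton}, which consists of norms on $\CC(V)$ and is homeomorphic to the open cone over $\DD(V)$. The inclusion of $\Sigma$ is a proper homotopy equivalence \cite[\S3]{Th}. So $V^\an \smallsetminus \Sigma$ is negligible, and
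$$H^i_c(V^\an) \cong \widetilde{H}^{i-1}(\DD(V)).$$
\end{enumerate}

\begin{lemma}\label{torsor}
Let $V_1 \to V$ be a torsor under a split torus $T$. Then there is a proper map $V_1^\an \to V^\an \times \ft$ over $V^\an$ with point-like fibers. In particular, $V_1 \to V$ is spherical of degree $\dim T$. If a finite group acts compatibly on $V_1$, $V$, and the group $T$, then the map can be chosen equivariant.
\end{lemma}

\begin{proof}
The torsor is Zariski locally trivial. Each local trivialization gives a tropicalization map to $\ft$, and two of them differ by a continuous function on the base. Consider the maps $V_1^\an \to \ft$ that are locally the sum of such a tropicalization and a continuous function on the base. A partition of unity produces one, and any one has the required property by (F4). These maps form a real affine space, so we can average over a finite group.
\end{proof}

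The next lemma lets us divide by a unipotent group, as one divides by the order of a $p$-subgroup in the finite case.

\begin{lemma}\label{cancel}
Let $K \supseteq \CC$ be a complete non-archimedean field and let $A \to \operatorname{Spec}K$ be a tower. Suppose that $A \to Q$ is a principal bundle under a unipotent group, and that $m:=\dim Q>0$. Then $Q$ is negligible.
\end{lemma}

\begin{proof}
The variety $Q$ is smooth and $A \to Q$ is a tower, so the Voevodsky motive of $Q$ is $\ZZ$. By duality and cancellation \cite[Theorems 4.3.7 and 4.3.1]{Vo}, its motive with compact support is $\ZZ(m)[2m]$, the $m$th power $\mathbb{L}^m$ of the Lefschetz motive. Choose a projective simple normal crossing compactification $D^{(0)}$ of $Q$, and let $D^{(i)}$ be the disjoint union of the $i$-fold intersections of boundary components. The weight complex
\begin{equation}\label{weight}
  \cdots \to D^{(2)} \to D^{(1)} \to D^{(0)}
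\end{equation}
of Gillet and Soul\'e \cite{GS} is a complex of effective integral Chow motives. Up to homotopy it depends only on the motive with compact support \cite[\S6]{Bo}. Hence it is homotopy equivalent to $\mathbb{L}^m$.

We claim that $V \mapsto H^j(V^\an)$, for $V$ smooth and projective, extends to an additive functor on effective Chow motives. Let $\mathcal{K}$ be a topological abelian group of type $K(\FF,j)$. For any smooth $V$, the group $H^j(V^\an)$ consists of the homotopy classes of maps $\varphi:V^\an \to \mathcal{K}$. An effective finite correspondence of degree $s$ from a smooth variety $V_1$ to $V$ is a morphism $V_1 \to V^s/\mathsf{S}_s$ \cite[Theorem 6.8]{SV}. The map $\sum_i \varphi \circ \mathrm{pr}_i$ on $(V^s)^\an$ is $\mathsf{S}_s$-invariant, so it pulls back to a continuous map $V_1^\an \to \mathcal{K}$. On points with values in algebraically closed valued fields, this just evaluates $\varphi$ on the image zero-cycle. The construction is therefore additive and compatible with composition, and it respects homotopies. Next, the sections $0$ and $1$ of $(V_1 \times \mathbb{A}^1)^\an \to V_1^\an$ are homotopic, through the Gauss points of the discs of radius at most $1$ about $0$ and $1$. So $\mathbb{A}^1$-homotopic correspondences act in the same way. For smooth projective varieties, finite correspondences modulo $\mathbb{A}^1$-homotopy are the Chow correspondences, see the proof of \cite[Proposition 2.1.4]{Vo}. This proves the claim.

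Since $\mathbb{P}^m$ is point-like, this functor vanishes on $\mathbb{L}^m$, and so it takes \eqref{weight} to an exact complex. Thus the Mayer--Vietoris spectral sequence
$$E_1^{ij}=H^j\bigl((D^{(i)})^\an\bigr) \Longrightarrow H^{i+j}_c(Q^\an)$$
has $E_2=0$.
\end{proof}

If $g=1$ and all the $C_j$ are central, then $a_1$ and $b_1$ commute up to a primitive $n$th root of unity, so they are simultaneously conjugate to multiples of the clock and shift matrices. Then $M$ is $\Gm^2$ for $\GL_n$ and a point for $\SL_n$, and $\DD(M)$ is $S^1$, respectively $S^{-1}=\varnothing$. From now on we assume that
\begin{equation}\label{standing}
  g \geq 2, \mbox{ or some }C_j\mbox{ is not central}.
\end{equation}
We cut the surface along the curve with monodromy $a_g$. Write $(a,b):=(a_g,b_g)$ and
$$Y:=\prod_j C_j \times G^{2g-2},\qquad \mu(y):=c_1 \cdots c_k[a_1,b_1] \cdots [a_{g-1},b_{g-1}].$$
Then
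\begin{equation}\label{cut}
  X=\{(y,a,b) \in Y \times G \times G \mid \mu(y)a=bab^{-1}\}.
\end{equation}
Let $M_\reg \subseteq M$ be the open subset on which $a$ is regular semisimple.

\begin{propo}\label{nonreg}
The variety $M \smallsetminus M_\reg$ is negligible.
\end{propo}

\begin{proof}
By Rosenlicht's theorem, the variety of pairs $(y,a)$ with $a$ not regular semisimple has a stratification by $\bar{G}$-stable subvarieties that admit geometric quotients. This stratifies $M \smallsetminus M_\reg$, and each stratum maps to the corresponding quotient. It suffices to show that the non-empty fibers are negligible. By (F2) we may enlarge the ground field $K$ of such a fiber by a finite extension, so that all objects chosen below are defined and split over $K$. The fiber is then $\mathcal{B}/H$ for some pair $(y,a)$, where
$$a':=\mu(y)a,\qquad \mathcal{B}:=\{b \in G \mid bab^{-1}=a'\},$$
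and $H$ is the stabilizer of $(y,a)$ in $\bar{G}$. The map $\mathcal{B} \to \mathcal{B}/H$ is a principal bundle. The group $H$ is connected, being the image of the unit group of an algebra.

Let $R$ be a Borel subgroup of $H$, with unipotent radical $U_0$. We view $U_0$ as a unipotent subgroup of $\GL_n$; it commutes with $a$, $a'$, and the components of $y$. The map $\mathcal{B}/R \to \mathcal{B}/H$ is proper and its fibers are forms of a flag variety, while $\mathcal{B}/U_0 \to \mathcal{B}/R$ is a torsor under a split torus. By (F3) and Lemma \ref{torsor}, it suffices to show that $\mathcal{B}/U_0$ is negligible.

Choose maximal unipotent subgroups $U_1$ of $L:=\CB_{\GL_n}(a)$ and $U_2$ of $\CB_{\GL_n}(a')$, both containing $U_0$. Then choose $b_0 \in \GL_n$ with
$$b_0ab_0^{-1}=a',\qquad b_0U_1b_0^{-1}=U_2.$$
We claim that
\begin{equation}\label{index}
  \dim U_0<\dim U_1.
\end{equation}
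Otherwise $U_0=U_1=U_2$, and this group is nontrivial since $a$ is not regular semisimple. Its fixed space is then nonzero, proper, and stable under $a$, $b_0$, and the components of $y$. As $\mu(y)[a,b_0]=1$, this contradicts \eqref{generic}.

By the Bruhat decomposition, the connected group $L$ is the disjoint union of the double cosets $U_1mU_1$, where $m$ runs over the normalizer of a maximal torus in a Levi factor of $L$. The Bruhat cells stratify $L$, and on each cell $m$ is a regular function of the point. Accordingly, $\mathcal{B}=G \cap b_0L$ is a disjoint union of sets
$$b_0U_1mU_1=U_2b_0mU_1.$$
Each of these is stable under conjugation by $U_0$, and is an affine space of dimension at least $\dim U_1$. By \eqref{index} and Lemma \ref{cancel}, the map $m$ has negligible fibers on each stratum of $\mathcal{B}/U_0$. Hence $\mathcal{B}/U_0$ is negligible.
\end{proof}

Let $B=TU$ be the upper triangular subgroup of $G$, with $T$ diagonal and $U$ unipotent, and let $\bar{B}$ and $\bar{T}$ be the images of $B$ and $T$ in $\bar{G}$. Let $W=\mathsf{S}_n$ be the Weyl group, with length function $l$ and longest element $w_0$. Fix the usual representatives $\dot{w} \in \SL_n$ for $w \in W$, and put
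$$N:=\dim U,\qquad e:=d-2r.$$
We now equip both sides of the cut with an invariant flag:
\begin{equation}\label{def-Z}
  Z:=\{(t,y,a,hB) \in T \times Y \times B \times G/B \mid a \in tU,~\mu(y)a \in htUh^{-1}\}.
\end{equation}
The group $\bar{B}$ acts on $Z$ over $T$, by conjugation on $y$ and $a$ and by translation on $hB$.

\begin{lemma}\label{strata}
The variety $Z$ has a stratification by $U$-stable subvarieties $Z_i$, $i \geq 0$, each with a $U$-invariant tower $Z_i \to \Theta_i$ over $T$, such that the following statements hold.
\begin{enumerate}[\rm(i)]
\item $Z_0$ is open, its tower has relative dimension $N$, and $\Theta_0 \cong T \times \Gm^{e+n-1}$ over $T$.
\item For $i>0$, the tower $Z_i \to \Theta_i$ has relative dimension greater than $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $xU,x'U \in G/U$, let $\pos(xU,x'U)$ be the unique $m \in \NB_G(T)$ with $x^{-1}x' \in UmU$. We write $l(m)$ for the length of its image in $W$. The group $G$ is transitive on the pairs in position $m$, with unipotent stabilizers of dimension $N-l(m)$. Let $F_0:=U \in G/U$. By a {\it chain} we mean a finite sequence in $G/U$ starting at $F_0$, and its {\it steps} are the positions of consecutive terms. We first attach a chain to each factor of $\mu(y)$.

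\smallskip
(a) For a commutator $[x,z]$, set
$$F_3:=z^{-1}F_0,\quad F_2:=x^{-1}F_3,\quad F_1:=zF_2,\quad F_4:=xF_1=[x,z]F_0.$$
These four equations are equivalent to
$$z(F_3,F_2)=(F_0,F_1),\qquad x(F_1,F_2)=(F_4,F_3).$$
So the chains $(F_0, \ldots,F_4)$ that occur are exactly those with steps of the form $m,m',m^{-1},m'^{-1}$. The pairs $(x,z)$ giving a fixed chain form a product of cosets of two unipotent groups, of total dimension
$$(N-l(m))+(N-l(m')).$$
Call this number the {\it excess} of the factor. It vanishes only if $m$ and $m'$ both lie over $w_0$.

\smallskip
(b) For a class $C=C_j$, choose $c \in C \cap T$ whose centralizer $L$ is the Levi subgroup of a standard parabolic subgroup $P=LU_P$. The map $C \to G/P$, $zcz^{-1} \mapsto zP$, has fiber $cU_P$ over $P$. Write the image of $x \in C$ as $u\dot{v}P$, where $u \in U$ and $v$ has minimal length in $vW_L$. By minimality,
$$U \cap \dot{v}P\dot{v}^{-1} \leq \dot{v}U\dot{v}^{-1},\qquad \dot{v}(U \cap L)\dot{v}^{-1} \leq U.$$
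The first inclusion shows that $F_1:=u\dot{v}U$ is well defined. Writing $x=u\dot{v}cu'\dot{v}^{-1}u^{-1}$ with $u' \in U_P$, we have
$$F_2:=xF_0=u\dot{v}cu'\dot{v}^{-1}U.$$
So the chain $(F_0,F_1,F_2)$ has steps $\dot{v}$, $c\dot{v}^{-1}$. The second inclusion shows that all chains with these steps occur. The elements $x$ giving a fixed chain are parametrized by a coset of $U_P \cap \dot{v}^{-1}U\dot{v}$. Its dimension $\dim U_P-l(v)$ is the excess of this factor. It vanishes only if $U\dot{v}P$ is open in $G$. In that case $2l(v)=\dim C$. If moreover $C$ is not central, then a reduced word for $v$ involves every simple reflection, because no proper parabolic subgroup of $G$ is transitive on $G/P$.

\smallskip
(c) Given $y \in Y$, translate the chain of each factor by the product of the preceding factors, and concatenate. This gives a chain from $F_0$ to $\mu(y)F_0$. Fix a reduced word for each element of $W$. Each step can then be written as $\dot{s}_1 \cdots \dot{s}_i\tau$, with $s_1 \cdots s_i$ the chosen reduced word and $\tau \in T$, and the chain has a unique refinement with these factors as steps. Call the refined chain $(F_0, \ldots,F_J)$. It depends $U$-equivariantly on $y$.

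For a point of $Z$, lift $hB$ to the unique $hU$ such that $\pos(hU,F_0)=\dot{w}$ for some $w \in W$, and set
$$p_j:=\pos(hU,F_j),\qquad 0 \leq j \leq J.$$
Suppose that $hU$, $F_{j-1}$, and the $j$th step are given. If the step is $\tau \in T$, then $F_j$ is determined and $p_j=p_{j-1}\tau$. If it is $\dot{s}$, with simple root $\alpha$, then $F_j$ runs over an affine line, and a calculation in $\SL_2$ gives the following alternatives.
\begin{itemize}
\item If $l(p_{j-1}\dot{s})>l(p_{j-1})$, then $p_j=p_{j-1}\dot{s}$ on the whole line. We call this an {\it ascent}.
\item Otherwise $p_j=p_{j-1}\dot{s}$ at exactly one point, and $F_j \mapsto p_j$ is an isomorphism from the rest of the line onto $p_{j-1}\alpha^\vee(\Gm)$.
\end{itemize}
Finally, given $t$, $y$, and $hB$, an element $a$ as in \eqref{def-Z} exists if and only if $h^{-1}\mu(y)t \in tUh^{-1}U$, that is,
\begin{equation}\label{end}
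  p_J=t\dot{w}t^{-1}.
\end{equation}
These elements $a$ then form a coset of $U \cap hUh^{-1}$, of dimension $N-l(w)$.

\smallskip
(d) Partition $Z$ first according to $w$ and the images in $W$ of the steps in (a) and (b), and then according to the images in $W$ of the $p_j$. At each stage the parts are preimages of Bruhat cells, so we obtain a stratification. For a stratum $Z_i$, let $\Theta_i$ be the variety of all values of $t$, the steps, and the $p_j$ that are allowed by (a), (b), (c). These data are $U$-invariant. To recover a point of $Z_i$ from them, we choose successively $hU$, the terms of the chain, the components of $y$, and $a$. Each choice is a locally trivial fibration in affine spaces, of the dimension computed above; for $hU$ this is $l(w)$. So $Z_i \to \Theta_i$ is a tower of relative dimension
\begin{equation}\label{reldim}
  N+(\mbox{sum of the excesses})+(\mbox{number of ascents}).
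\end{equation}

Suppose that \eqref{reldim} equals $N$. Then all excesses vanish, and by \eqref{standing} every simple reflection occurs among the steps. There are no ascents, so $l(p_j)$ is non-increasing in $j$. By \eqref{end}, $p_0$ and $p_J$ both lie over $w$, and hence so does every $p_j$. It follows that $l(ws)<l(w)$ for every simple reflection $s$, that is, $w=w_0$. Thus there is exactly one such stratum $Z_0$. It is open, since all of its relative positions are the generic ones.

On $Z_0$, the steps in (a) are parametrized by $T^{2g-2}$, and the number of steps of the form $\dot{s}$ is
$$J_0=(4g-4)N+\sum_j\dim C_j.$$
Each of the latter contributes a coordinate $z_\nu \in \Gm$. The only relation is \eqref{end}, which reads
$$\tau\prod_{\nu=1}^{J_0}\alpha_\nu^\vee(z_\nu)=\dot{w}_0^{-1}t\dot{w}_0t^{-1},$$
where $\tau$ is the product of the steps lying in $T$. By (a) and (b), $\det\tau=1$. Every simple coroot occurs, and the simple coroots define an isomorphism $\Gm^{n-1} \to T \cap \SL_n$. So we can solve uniquely for $n-1$ of the $z_\nu$. This leaves $t$ and
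$$(2g-2)r+J_0-(n-1)=e+n-1$$
free coordinates in $\Gm$.
\end{proof}

Let $T_\reg$ be the set of regular elements of $T$. Let $T_\gen$ be the set of $t \in T$ such that \eqref{generic} still holds after the classes of $t$ and $t^{-1}$ are added to $C_1, \ldots,C_k$. Both sets are open and $W$-stable, and
\begin{equation}\label{one}
  1 \in T_\gen.
\end{equation}
Write $x \sim x'$ if two matrices have the same characteristic polynomial, and define
$$\begin{aligned}
  \tM &:= \{(t,y,a,b) \in T_\reg \times X \mid a \sim t\}/\bar{G},\\
  M' &:= \{(t,y,a) \in T_\gen \times Y \times G \mid a \sim \mu(y)a \sim t\}/\bar{G}.
\end{aligned}$$
In the second line the tuples $(y,a)$ are irreducible, by the definition of $T_\gen$. So both quotient maps are principal bundles. The group $W$ acts on $\tM$ and $M'$ through the coordinate $t$ alone, and $\tM/W=M_\reg$.

\begin{propo}\label{gow}
The following statements hold.
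\begin{enumerate}[\rm(i)]
\item The map $\tM \to T_\reg$ is spherical of degree $e+r$.
\item The map $M' \to T_\gen$ is spherical of degree $e$.
\end{enumerate}
\end{propo}

\begin{proof}
Suppose that $Z$ is a principal $U$-bundle over a variety $Z/U$ after restriction to an open set $T_0 \subseteq T$, and work over $T_0$. For $i>0$, the fibers of $Z_i/U \to \Theta_i$ are negligible by Lemmas \ref{cancel} and \ref{strata}. The morphism $Z_0/U \to \Theta_0$ of smooth connected varieties is bijective, hence an isomorphism. By (F4) we conclude that
\begin{equation}\label{ZU}
  Z/U \to T_0\mbox{ is spherical of degree }e+n-1.
\end{equation}

\smallskip
(i) Take $T_0=T_\reg$. Each $a \in tU$ is conjugate to $t$ by a unique element of $U$, and $hB$ is determined by $t$ and $\mu(y)a$. So \eqref{ZU} applies, with
$$Z/U=\{(t,y) \mid \mu(y)t \sim t\}.$$
The variety $\{(t,y,b) \mid \mu(y)t=btb^{-1}\}$ is a $T$-torsor over $Z/U$ and a $\bar{T}$-torsor over $\tM$. Since $\dim T=r$ and $\dim\bar{T}=n-1$, the statement follows from Lemma \ref{torsor}.

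\smallskip
(ii) Take $T_0=T_\gen$. Define $M''$ in the same way as $M'$, but adding to $(t,y,a)$ a complete flag stable under $a$ and a complete flag stable under $\mu(y)a$, each with ordered eigenvalues $t$. Then $Z \to M''$ is a principal $\bar{B}$-bundle. So \eqref{ZU} applies, $Z/U \to M''$ is a $\bar{T}$-torsor, and $M'' \to T_\gen$ is spherical of degree $e$.

We can build the two flags one subspace at a time, by choosing a line in a nonzero eigenspace of the quotient by the previous subspace. Hence $M'' \to M'$ is a composite of proper maps whose geometric fibers are projective spaces. By (F3) it is spherical of degree $0$, and we are done.
\end{proof}

To return to $M_\reg$ we must divide by $W$. This group does not act freely on $T_\reg^\an$, and $\ell$ may divide its order, so torsion could appear in the quotient. The next lemma rules this out. It is the reason why Proposition \ref{gow}(ii) includes non-regular elements $t$.

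\begin{lemma}\label{smith}
Let $\Gamma$ be a finite group, and let $f:E \to S$ be a $\Gamma$-equivariant map that is spherical of degree $e$. Assume that
\begin{enumerate}[\rm(a)]
\item $S^P$ is connected for every $\ell$-subgroup $P \leq \Gamma$, including $P=1$; and
\item $\Gamma$ fixes a point $s_0 \in S$ and acts trivially on $E_{s_0}$.
\end{enumerate}
Then, for any $\Gamma$-equivariant map $S' \to S$, the map $(E \times_S S')/\Gamma \to S'/\Gamma$ is spherical of degree $e$.
\end{lemma}

\begin{proof}
First we show that
\begin{equation}\label{fixed}
  H^*_c(E_s) \to H^*_c(E_s^P)\mbox{ is bijective for every }\ell\mbox{-subgroup }P\mbox{ and every }s \in S^P.
\end{equation}
We use induction on $|P|$, the case $P=1$ being clear. Let $P_1 \lhd P$ have index $\ell$. By induction we may replace $S$ by $S^P$, $E$ by the part of $E^{P_1}$ over $S^P$, and $P$ by $P/P_1$. So we assume that $|P|=\ell$ and that $P$ acts trivially on the connected space $S$.

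Let $f_0:E^P \to S$ be the restriction of $f$. Then $Rf_!\FF \to Rf_{0!}\FF$ is a morphism of complexes of sheaves of $\FF P$-modules, and we take its group hypercohomology with respect to $P$. On the stalk at $s$, the third term of the resulting long exact sequence is $H^*_c((E_s \smallsetminus E_s^P)/P)$, since $P$ acts freely off $E^P$. This vanishes above a degree independent of $s$. As $H^i(P,\FF) \cong \FF$ for all $i \geq 0$, in any sufficiently large degree we obtain an isomorphism of sheaves
$$\FF_S \cong \bigoplus_j R^jf_{0!}\FF.$$
The constant sheaf $\FF_S$ is indecomposable, so only one summand is nonzero. By (b), it is the one with $j=e$. Now $R^ef_!\FF \to R^ef_{0!}\FF$ is a map of constant sheaves that is bijective at $s_0$, hence everywhere. This proves \eqref{fixed}.

\smallskip
Return to the original $E$ and $S$. By (b), a generating section of the constant sheaf $R^ef_!\FF$ is $\Gamma$-invariant. Let $\Delta \leq \Gamma$ fix $s \in S$, and let $P$ be a Sylow $\ell$-subgroup of $\Delta$. By \eqref{fixed} and (F1), both $E_s \smallsetminus E_s^P$ and its quotient by $P$ are negligible. So the second of the pullback maps
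$$H^*_c(E_s/\Delta) \to H^*_c(E_s/P) \to H^*_c(E_s)$$
is bijective. The first is injective by transfer. Furthermore, $\Delta$ acts trivially on $H^*_c(E_s)$, so the transfer of a class $\xi \in H^*_c(E_s/P)$ has the same pullback to $E_s$ as $[\Delta:P]\,\xi$. It follows that the composite is bijective.

Finally, let $f':E \times_S S' \to S'$ be the projection, let $\bar{f}$ be the map in the statement, and let $\pi:S' \to S'/\Gamma$. The fiber of $\bar{f}$ at $\pi(s')$ is $E_s/\Delta$, where $s$ is the image of $s'$ and $\Delta$ is the stabilizer of $s'$. By the previous paragraph, $R^j\bar{f}_!\FF=0$ for $j \neq e$, and the pullback map
$$R^e\bar{f}_!\FF \to (\pi_*R^ef'_!\FF)^\Gamma \cong \FF_{S'/\Gamma}$$
is bijective on stalks.
\end{proof}

\begin{propo}\label{reg}
The group $H^i_c(M_\reg^\an)$ is $\FF$ for $i=d$, and is $0$ otherwise.
\end{propo}

\begin{proof}
Let $\Sigma \subseteq T_\reg^\an$ be the skeleton of a $W$-equivariant simple normal crossing compactification of $T_\reg$. It is $W$-stable, and it lies in $T_\gen^\an$ because its points are norms on $\CC(T)$. Let $\tM_\Sigma$ and $M'_\Sigma$ be its preimages in $\tM^\an$ and $(M')^\an$. By (F5) and Proposition \ref{gow}(i), $\tM^\an \smallsetminus \tM_\Sigma$ is negligible. Using (F1), we obtain
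\begin{equation}\label{step1}
  H^i_c(M_\reg^\an)=H^i_c(\tM^\an/W) \cong H^i_c(\tM_\Sigma/W).
\end{equation}

Over $T_\reg \cap T_\gen$, forgetting $b$ defines a map $\tM \to M'$. The ordering $t$ of the eigenvalues identifies $\CB_G(a)$ with $T$, so by \eqref{cut} this map is a $T$-torsor, compatibly with the actions of $W$. Lemma \ref{torsor} gives a proper $W$-equivariant map $\tM_\Sigma \to M'_\Sigma \times \ft$ with point-like fibers. By (F1), the induced map of quotients also has point-like fibers, and so
\begin{equation}\label{step2}
  H^i_c(\tM_\Sigma/W) \cong H^i_c\bigl((M'_\Sigma \times \ft)/W\bigr).
\end{equation}

Next we apply Lemma \ref{smith} to $(M')^\an \to T_\gen^\an$, which is spherical of degree $e$ by Proposition \ref{gow}(ii). The retraction in (F4) is $W$-equivariant and preserves $T_\gen^\an$. Hence $(T_\gen^\an)^P$ deformation retracts onto the vector space $\ft^P$ for any $P \leq W$, and condition (a) holds. Condition (b) holds with $s_0=1$, by \eqref{one} and because $W$ acts only on the coordinate $t$. Taking $S'=\Sigma \times \ft$, we get
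\begin{equation}\label{step3}
  H^i_c\bigl((M'_\Sigma \times \ft)/W\bigr) \cong H^{i-e}_c\bigl((\Sigma \times \ft)/W\bigr) \cong H^{i-e}_c\bigl((T_\reg^\an \times \ft)/W\bigr),
\end{equation}
where the last isomorphism again comes from (F5) and (F1).

If $x \in T^\an \smallsetminus T_\reg^\an$, then the stabilizer $W_x$ contains a reflection. Let $W_1 \lhd W_x$ be generated by the reflections in $W_x$. Then $\ft/W_1$ is a closed chamber, homeomorphic to $\RR^{r-m} \times [0,\infty)^m$ with $m \geq 1$. So it is negligible, and by (F1) so is $\ft/W_x$. The latter is the fiber of $(T^\an \times \ft)/W \to T^\an/W$ at the image of $x$. Together with (F4) and (F1), this shows that
\begin{equation}\label{step4}
  H^*_c\bigl((T_\reg^\an \times \ft)/W\bigr) \cong H^*_c\bigl((T^\an \times \ft)/W\bigr) \cong H^*_c\bigl((\ft \times \ft)/W\bigr).
\end{equation}
The elementary symmetric functions identify $(\ft \times \ft)/W=(\ft \otimes_\RR \CC)/W$ with $\CC^r=\RR^{2r}$ in its usual topology. Since $e+2r=d$, the statement follows from \eqref{step1}--\eqref{step4}.
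\end{proof}

\begin{theor}\label{main}
Let $G$ be $\GL_n(\CC)$ or $\SL_n(\CC)$, let $g \geq 1$, and let $C_1, \ldots,C_k$ be any semisimple classes satisfying \eqref{generic}. Then the dual boundary complex of the $d$-dimensional character variety $M$ in \eqref{def-M} is homotopy equivalent to $S^{d-1}$.
\end{theor}

\begin{proof}
We may assume \eqref{standing}. By Proposition \ref{reg}, $M_\reg \neq \varnothing$. For $\GL_n$, the variety $M$ is connected by \cite[Theorem 1.1.1]{HLR2}. Hence the components of $X_{\SL_n}$ are permuted transitively by the abelian group that multiplies the $a_i$ and $b_i$ by $n$th roots of unity. At a point where $a_g$ is regular semisimple, we can move $b_g$ in the connected set $b_g\CB_{\SL_n}(a_g)$. So multiplying $b_g$ by a root of unity fixes one component, and therefore all of them. The same holds for the other $2g-1$ matrices, because the commutators can be permuted up to conjugation and $[a,b]=[aba^{-1},a^{-1}]$. Thus $M$ is connected for $\SL_n$ as well.

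By Propositions \ref{nonreg} and \ref{reg} and (F5), $\DD(M)$ has the $\FF_\ell$-cohomology of $S^{d-1}$. This holds for every prime $\ell$, and $\DD(M)$ is a finite complex, so it has the integral homology of $S^{d-1}$. Note that $d$ is even and positive. If $d=2$, then $\DD(M)$ is a graph and we are done.

Suppose that $d \geq 4$, and let $\bar{M}$ be a projective simple normal crossing compactification with boundary $\partial$. In the proof of Proposition \ref{gow}(i), the $T$-torsor over $Z_0/U$ is a rational variety which maps onto a non-empty open subset of $\tM$, and so dominates $M$. Thus $\bar{M}$ is unirational, and it is simply connected by \cite{Se}. Since $M$ is smooth and affine of dimension at least $3$, the Morse-theoretic proof of the Lefschetz theorem \cite[\S7]{Mi} gives $\pi_1(\partial) \cong \pi_1(\bar{M})=1$. The strata of $\partial$ are connected, so $\pi_1(\partial)$ surjects onto $\pi_1(\DD(M))$. Hence $\DD(M)$ is a simply connected complex with the homology of $S^{d-1}$, and the theorems of Hurewicz and Whitehead complete the proof.
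\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Take $k=1$ and $C_1=\{\zeta^{-1}I_n\}$. Condition \eqref{generic} says that $\zeta^m \neq 1$ for $0<m<n$, so Theorem \ref{main} applies.
\end{proof}

Theorem \ref{main} and Su's theorem together prove the conjecture for all generic $\GL_n$-character varieties with semisimple monodromy, except those of genus $0$ with no regular class, where there is no non-separating curve to cut. We have not treated singular character varieties, for which the proof of \eqref{index} breaks down. Nor have we addressed the stronger prediction of \cite{KNPS} that the map from a neighborhood of infinity to $\DD(M)$ agrees up to homotopy with the map induced by the Hitchin fibration.

\end{document}
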